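\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,bm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cpc}{Cap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Newt}{Newt}

\title{Schrijver's Inequality and the Lower Matching Bound\\ for Arbitrary Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
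Schrijver's inequality is the optimal exponential lower bound on the number of perfect matchings of a regular bipartite graph. The lower matching conjecture, now a theorem of Csikv\'ari, extends it to matchings of every size. Real stable polynomials carry bounds of this type to mixed discriminants and separable quantum permanents. General matroids give rise only to log-concave polynomials, and the bounds obtained from those are weaker by an exponential factor.

In this paper we remove that loss. First, we prove that Schrijver's inequality, the lower matching bound, and the weighted Bethe bound hold with the same constants for the common independent sets of any two matroids. This determines, up to a factor of $e\sqrt{k}$, the least number of common independent $k$-sets of two rank $n$ matroids which can each be partitioned into $d$ bases. Second, we prove the sharp capacity bound for the sum of the coefficients of a multiaffine real stable polynomial over the independent sets of any matroid. Both results hold even though the inner product inequality behind the real stable case is false for matroids.
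\end{abstract}

\section{Introduction}

Two lower bounds on the permanent underlie much of the theory of polynomial capacity. One is the van der Waerden bound, which is tight for dense matrices. The other is due to Schrijver \cite{Sch98}: a $d$-regular bipartite multigraph with $n$ vertices on each side has at least
\begin{equation}\label{eq:schrijver}
    \left(\frac{(d-1)^{d-1}}{d^{d-2}}\right)^n
\end{equation}
perfect matchings. The base of this exponential is optimal for every $d$ \cite{SV80}.

Gurvits proved both bounds using real stable polynomials \cite{Gur08}. He later deduced from Schrijver's work that the Bethe approximation is a lower bound for the permanent \cite{Gur11}. Anari and Oveis Gharan \cite{AO17} extended this to an inequality for the inner product of two real stable polynomials. Recently Gurvits and Leake \cite{GL26} used that inequality to give Schrijver-type bounds for mixed discriminants and for quantum permanents of separable operators.

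The van der Waerden bound does not need stability. It holds for strongly log-concave polynomials \cite{Gur09}, and \cite{GL26} shows that even the uniqueness of its minimizer survives. That class contains the basis generating polynomial of every matroid \cite{AOV21,BH20}. Since bipartite matchings are the common independent sets of two partition matroids, it is natural to ask whether Schrijver's bound survives as well.

The goal of this paper is to answer this question. We $(1)$ prove Schrijver's inequality and its main strengthenings for two arbitrary matroids, $(2)$ prove the corresponding bound for one real stable polynomial and one arbitrary matroid, and $(3)$ give examples which show the limits of both results. See Section~\ref{sec:prelims} for notation.

\subsection{Main Result: Two Arbitrary Matroids}

Friedland, Krop, and Markstr\"om \cite{FKM08} conjectured a version of \eqref{eq:schrijver} for matchings of every size. Its asymptotic form was proven in \cite{Gur11}, and the full conjecture was proven by Csikv\'ari.

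\begin{theorem}[\cite{Csi17}]\label{thm:csikvari}
    For $0 \leq k \leq n$, the number of $k$-edge matchings of a $d$-regular bipartite graph with $n$ vertices on each side is at least
    \[
        L(n,d,k) := \binom{n}{k}^2 \left(\frac{dk}{n}\right)^k \left(1-\frac{k}{dn}\right)^{dn-k}.
    \]
\end{theorem}

Our first main result is that the same bound holds for all matroids.

\begin{theorem}\label{thm:main-count}
    Let $M_1,M_2$ be matroids of rank $n$ on the same ground set, each of which can be partitioned into $d$ bases. Then for $0 \leq k \leq n$ they have at least $L(n,d,k)$ common independent sets of size $k$. In particular, they have at least $\left((d-1)^{d-1}/d^{d-2}\right)^n$ common bases.
\end{theorem}

The two partitions need not be related. The theorem follows from a capacity bound which assumes no regularity. We write $P(M)$ for the independence polytope of $M$.

\begin{theorem}\label{thm:main-bethe}
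    Let $M_1,M_2$ be matroids on the same ground set, and let $g(\bm{x})$ be the sum of $\bm{x}^I$ over their common independent sets $I$. If $\bm{b} \in P(M_1)$, $\bm{c} \in P(M_2)$, and $\bm{0} \leq \bm{a} \leq \bm{b},\bm{c}$, then
    \[
        \cpc_{\bm{a}}(g) \geq \frac{(\bm{1}-\bm{a})^{\bm{1}-\bm{a}}}{\bm{a}^{\bm{a}}} \cdot \frac{\bm{b}^{\bm{b}-\bm{a}}}{(\bm{b}-\bm{a})^{\bm{b}-\bm{a}}} \cdot \frac{\bm{c}^{\bm{c}-\bm{a}}}{(\bm{c}-\bm{a})^{\bm{c}-\bm{a}}}.
    \]
    In particular, if $\bm{a}$ lies in both base polytopes, then for all weights $\bm{w} > \bm{0}$,
    \begin{equation}\label{eq:bases}
        \sum_{B \in \B(M_1) \cap \B(M_2)} \bm{w}^B \geq \prod_i \left(\frac{w_i}{a_i}\right)^{a_i} (1-a_i)^{1-a_i}.
    \end{equation}
\end{theorem}

For bipartite graphs these are the Bethe bounds of Lelarge \cite{Lel17} and Gurvits \cite{Gur11}. For matroids represented by tight frames in $\C^n$, \eqref{eq:bases} follows from real stability; see Section~\ref{sec:aside}. That approach cannot reach all matroids, since the bases of the Fano matroid are not the support of any stable polynomial \cite{Bra07}.

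The general bound to compare with is that of Anari, Oveis Gharan, and Vinzant \cite[Sec.~7]{AOV21}. They show that there are at least $\exp(\sum_i H(a_i) - 3n)$ common bases, where $H$ is the binary entropy. In the setting of Theorem~\ref{thm:main-count}, this is less than $1$ for all $d \leq 7$. The bound \eqref{eq:bases} is larger by a factor of at least $e^n$ for every $\bm{a}$. It replaces $3n$ by $2n$, and complete bipartite graphs show that the constant $2$ is optimal. Common bases can now be counted approximately by randomized algorithms \cite{Ope26a,CL26}, but that is a separate question from how few there can be.

The proofs are in Section~\ref{sec:two}. We minimize the logarithmic gap between the two sides, and we compare the Hessian at a minimizer with the dimension of the face containing it. The idea of bounding maximum entropy through face dimension comes from the work \cite{Ope26b} on perfect matchings in general graphs. To handle independent sets we also need a matroid version of the entropy of the unmatched vertices, which we construct in Section~\ref{sec:vacancy}.

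\subsection{Main Result: A Real Stable Polynomial and an Arbitrary Matroid}

Given a multiaffine polynomial $p(\bm{x}) = \sum_S p_S \bm{x}^S$ and a matroid $M$, define
\[
    p_M(\bm{x}) = \sum_{I \in \I(M)} p_I \bm{x}^I.
\]
Sums of this type include the normalizing constants of matroid-constrained determinantal processes. They were bounded via capacity in \cite{SV17,AO17} when the matroid is itself described by a real stable polynomial. Our second main result needs no assumption on the matroid.

\begin{theorem}\label{thm:main-stable}
    Let $p$ be a multiaffine real stable polynomial with non-negative coefficients, and let $M$ be any matroid on its variables. If $\bm{0} \leq \bm{a} \leq \bm{b} \in P(M)$, then
    \[
        \cpc_{\bm{a}}(p_M) \geq (\bm{1}-\bm{a})^{\bm{1}-\bm{a}} \cdot \frac{\bm{b}^{\bm{b}-\bm{a}}}{(\bm{b}-\bm{a})^{\bm{b}-\bm{a}}} \cdot \cpc_{\bm{a}}(p).
    \]
\end{theorem}

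Equality holds when $p = \prod_i (1+x_i)$, $M$ is a direct sum of loopless rank one matroids, and $\bm{b}$ is the rescaling of $\bm{a} > \bm{0}$ with sum $1$ on each summand.

The theorem has a probabilistic reading. Let $S$ be a strongly Rayleigh random set \cite{BBL09} with marginals $\bm{a}$, so that its generating polynomial is real stable and has $\bm{a}$-capacity $1$. If $\bm{a} \in \theta P(M)$ for some $0 < \theta \leq 1$, then taking $\bm{b} = \bm{a}/\theta$ and using $(1-t)^{1-t} \geq e^{-t}$ gives the birthday-type bound
\[
    \Pr[S \text{ is independent in } M] \geq \exp\Big(-\E|S| \cdot \sum_{j \geq 1} \frac{\theta^j}{j(j+1)}\Big).
\]
The proof of Theorem~\ref{thm:main-stable} is in Section~\ref{sec:stable}. Components of $M$ of rank at most two are removed using \cite{AO17}, and a Hessian argument takes over exactly at rank three.

\subsection{Main Result: Failure of Stronger Bounds}

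Our first negative result says that Theorem~\ref{thm:main-count} is within a small factor of the truth for all values of the parameters. It is the usual random construction of \cite{SV80,FKM08}, and we include it for completeness.

\begin{proposition}\label{prop:sharp}
    For all $d \geq 1$ and $1 \leq k \leq n$, there are matroids as in Theorem~\ref{thm:main-count} with at most $e\sqrt{k} \cdot L(n,d,k)$ common independent sets of size $k$.
\end{proposition}

The second says that our theorems cannot be obtained by extending the inequality of \cite{AO17} to log-concave polynomials.

\begin{proposition}\label{prop:fail}
    Theorem~\ref{thm:main-stable} and the inner product inequality (Theorem~\ref{thm:AO}) both become false if $p$ is only assumed to be strongly log-concave. They fail for a rescaling of the basis generating polynomial of a binary matroid.
\end{proposition}

Both are proven in Section~\ref{sec:failure}.

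\subsection{Open Questions}

We do not settle the question of \cite{GL26} on whether the quantum permanent of a separable doubly stochastic operator is at least $\frac{n!}{n^n}$. Our results concern the Schrijver-type bound which is given there in its place. They suggest two further questions. The first is not ruled out by Proposition~\ref{prop:fail}.

\begin{question}
    For multiaffine $n$-homogeneous strongly log-concave $p,q$, is it always true that $\sum_S p_S q_S \geq e^{-n} \bm{a}^{\bm{a}} \cpc_{\bm{a}}(p) \cpc_{\bm{a}}(q)$?
\end{question}

\begin{question}
    For fixed $n,d,k$, is the number of common independent $k$-sets in Theorem~\ref{thm:main-count} always minimized by the two matroids of a bipartite multigraph?
\end{question}

\subsection{AI Declaration}

This paper was written by an AI system (Claude). Its proofs have not been refereed or machine-checked.

\section{Preliminaries}\label{sec:prelims}

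Vectors are indexed by a finite set $E$, and inequalities between them are entrywise. For $S \subseteq E$ we let $\bm{1}_S$ be its indicator vector, and we write $\bm{a}(S) = \sum_{i \in S} a_i$ and $\bm{x}^S = \prod_{i \in S} x_i$. We also write $\bm{x}^{\bm{a}} = \prod_i x_i^{a_i}$, where a factor with exponent $0$ equals $1$. The entrywise product is $\bm{x} \odot \bm{y}$, the positive semidefinite order is $\preceq$, and $\Sigma^+$ is the pseudoinverse of $\Sigma$. All polynomials are multiaffine with non-negative coefficients unless stated otherwise.

\subsection{Matroid Polytopes}

A matroid $M$ on $E$ has independent sets $\I(M)$ and bases $\B(M)$. The convex hulls of their indicator vectors are the \textbf{independence polytope} $P(M)$ and the \textbf{base polytope} $P_B(M)$. A non-negative vector lies in $P(M)$ if and only if it is dominated by a point of $P_B(M)$. Every matroid is the direct sum of its connected components. We write $r_U$ for the rank of a component $U \subseteq E$.

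We use two standard facts.

\begin{theorem}[Edmonds; see {\cite[Ch.~41]{Sch03}}]\label{thm:edmonds}
    The polytope $P(M_1) \cap P(M_2)$ is the convex hull of the vectors $\bm{1}_I$ for $I \in \I(M_1) \cap \I(M_2)$.
\end{theorem}

\begin{lemma}[see {\cite[Sec.~2]{FS05}}]\label{lem:faces}
    Every non-empty face of $P_B(M)$ is the base polytope of a matroid. The affine hull of $P_B(M)$ is given by the equations $\bm{b}(U) = r_U$, one for each component $U$.
\end{lemma}

The next result is used only to pass from capacity to a single coefficient.

\begin{theorem}[{\cite[Cor.~1]{Sch26}}]\label{thm:lc}
    If $N_k$ is the number of common independent $k$-sets of two matroids, then $N_k^2 \geq N_{k-1}N_{k+1}$ for all $k \geq 1$.
\end{theorem}

\subsection{Polynomial Capacity}

The \textbf{$\bm{a}$-capacity} of $g$ and its logarithm are
\[
    \cpc_{\bm{a}}(g) = \inf_{\bm{x} > \bm{0}} \frac{g(\bm{x})}{\bm{x}^{\bm{a}}}, \qquad h_g(\bm{a}) = \log \cpc_{\bm{a}}(g).
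\]
Since $\log g(e^{\bm{y}})$ is convex, the infimum is attained at any $\bm{x} > \bm{0}$ with $x_i \partial_{x_i} \log g(\bm{x}) = a_i$ for all $i$. We let $\Newt(g)$ denote the Newton polytope of $g$. The following is standard, and we include a proof because we need it on the boundary of $\Newt(g)$.

\begin{lemma}\label{lem:hessian}
    For $g \neq 0$, the function $h_g$ is finite and continuous on $\Newt(g)$. For each $\bm{a} \in \Newt(g)$ there is a random set $S$ in the support of $g$, with $\E[\bm{1}_S] = \bm{a}$ and covariance matrix $\Sigma$, such that:
    \begin{enumerate}
        \item if $\bm{a} + t\bm{v} \in \Newt(g)$ for all small $|t|$, then $\bm{v}$ is in the range of $\Sigma$, and $t \mapsto h_g(\bm{a}+t\bm{v})$ is smooth near $0$ with second derivative $-\bm{v}^\top \Sigma^+ \bm{v}$ at $0$, and
        \item if $\bm{a}$ is in the relative interior of $\Newt(g)$, then $S$ has generating polynomial $g(\bm{z} \odot \bm{x})/g(\bm{z})$ for some $\bm{z} > \bm{0}$.
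    \end{enumerate}
\end{lemma}
\begin{proof}
    As an infimum of affine functions, $h_g$ is concave and upper semicontinuous. It is finite at the vertices of $\Newt(g)$, and hence on all of $\Newt(g)$. A finite concave function on a polytope is lower semicontinuous \cite[Thm.~10.2]{Roc70}, so $h_g$ is continuous there.

    Let $F$ be the face with $\bm{a}$ in its relative interior, and let $g_F$ consist of the terms of $g$ on $F$. Then $h_g = h_{g_F}$ on $F$. Indeed $g \geq g_F$, and the reverse inequality follows by substituting $\bm{x} \odot e^{s\bm{u}}$, where $\bm{u}$ exposes $F$, and letting $s \to \infty$.

    Let $W$ be the linear space parallel to $F$. For $\bm{a}'$ in the relative interior of $F$, the function $\log g_F(e^{\bm{y}}) - \langle \bm{a}',\bm{y} \rangle$ is invariant under $W^\perp$ and coercive on $W$. Its Hessian is the covariance of the distribution proportional to the terms of $g_F(e^{\bm{y}})$, and this has range $W$. At the minimizer that distribution has mean $\bm{a}'$. Let $S$ have this distribution for $\bm{a}' = \bm{a}$. Any $\bm{v}$ as in $(1)$ lies in $W$, and $(1)$ is the formula for the Hessian of a Legendre transform. If $F = \Newt(g)$ then $g_F = g$, which gives $(2)$.
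\end{proof}

\subsection{Real Stable Polynomials}

A real polynomial is \textbf{real stable} if it is identically zero or has no zeros with all variables in the open upper half-plane. An example is $\det(I + \sum_i x_i \bm{u}_i\bm{u}_i^\top)$ for real vectors $\bm{u}_i$. Real stability is preserved by positive scalings and real specializations of the variables. If $p$ and $q$ are real stable, then so is $q(\partial)p$ \cite{LS81}.

\begin{theorem}[{\cite[Thm.~1.1]{AO17}}]\label{thm:AO}
    If $p,q$ are real stable and $\bm{a} \in [0,1]^E$, then
    \[
        \sum_S p_S q_S \geq \bm{a}^{\bm{a}} (\bm{1}-\bm{a})^{\bm{1}-\bm{a}} \cpc_{\bm{a}}(p) \cpc_{\bm{a}}(q).
    \]
\end{theorem}

\begin{lemma}\label{lem:cov}
    Suppose a random set has real stable generating polynomial $p$, marginals $\bm{a}$, and covariance matrix $C$. Then $C \preceq \diag(\bm{a})$ and $C \preceq \diag(\bm{1}-\bm{a})$.
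\end{lemma}
\begin{proof}
    The polynomial $p$ is log-concave on the positive orthant \cite[Sec.~2.3]{AO17}, and $\nabla^2 \log p(\bm{1}) = C - \diag(\bm{a})$. This gives the first bound. The complement of the set has the same covariance and the real stable generating polynomial $\bm{x}^E p(1/\bm{x})$, which gives the second.
\end{proof}

\section{The Vacancy Entropy of a Matroid}\label{sec:vacancy}

The Bethe bound for matchings has one term for each vertex, which accounts for that vertex being unmatched. A matroid has no vertices. In this section we define a replacement for those terms, and we show that it is locally a sum over the components of a smaller matroid.

Define $\eta(t) = -(1-t)\log(1-t)$ on $[0,1]$. Then $\eta(0) = \eta(1) = 0$, $0 \leq \eta(t) \leq t$, and $\eta''(t) = -\frac{1}{1-t}$. It follows that
\[
    b \,\eta(a/b) = (b-a)\log\frac{b}{b-a},
\]
taken to be $0$ when $a = b$, is continuous and concave on $0 \leq a \leq b$ and non-decreasing in $b$.

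\begin{definition}
    The \textbf{vacancy entropy} of $M$ at $\bm{a} \in P(M)$ is
    \[
        \Xi_M(\bm{a}) = \max\Big\{\sum_i b_i \,\eta(a_i/b_i) : \bm{a} \leq \bm{b} \in P(M)\Big\}.
    \]
\end{definition}

By monotonicity the maximum is attained in $P_B(M)$, and by compactness $\Xi_M$ is upper semicontinuous. If $a_i \in \{0,1\}$ then the $i$th term vanishes, so deleting $i$ does not decrease $\Xi_M(\bm{a})$.

For $\bm{0} < \bm{a} \in P(M)$, define $\widehat{\bm{a}}$ by
\[
    \widehat{a}_i = \frac{r_U}{\bm{a}(U)}\, a_i, \quad \text{where $U$ is the component of $M$ containing $i$.}
\]
Then $\widehat{\bm{a}} \geq \bm{a}$, and $\widehat{\bm{a}}$ lies in the affine hull of $P_B(M)$. For $\bm{a} \leq \bm{b} \in P_B(M)$, Jensen's inequality on each component gives
\begin{equation}\label{eq:jensen}
    \sum_i b_i \,\eta(a_i/b_i) \leq \sum_U r_U \,\eta\big(\bm{a}(U)/r_U\big) = \sum_i \widehat{a}_i \,\eta(a_i/\widehat{a}_i),
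\end{equation}
with equality only if $\bm{b} = \widehat{\bm{a}}$.

\begin{definition}
    We say $M$ is \textbf{adapted} to $\bm{a}$ if $\bm{0} < \bm{a} \in P(M)$ and $\widehat{\bm{a}}$ is in the relative interior of $P_B(M)$. A component $U$ is \textbf{tight} if $\bm{a}(U) = r_U$, and \textbf{slack} otherwise. We let $T_M$ be the space of $\bm{v} \in \R^E$ with $\bm{v}(U) = 0$ for all tight $U$.
\end{definition}

\begin{lemma}\label{lem:local}
    Let $M$ be adapted to $\bm{a}$. Then $a_i < 1$ unless $i$ is a coloop. Further, every $\bm{a}' \in \bm{a} + T_M$ close enough to $\bm{a}$ lies in $P(M)$ and satisfies
    \[
        \Xi_M(\bm{a}') = \sum_U r_U \,\eta\big(\bm{a}'(U)/r_U\big).
    \]
    In particular, the second derivative of $\Xi_M$ at $\bm{a}$ in a direction $\bm{v} \in T_M$ is
    \[
        -\sum_{U \text{ slack}} \frac{\bm{v}(U)^2}{r_U - \bm{a}(U)}.
    \]
\end{lemma}
\begin{proof}
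    If $a_i = 1$ then $\widehat{a}_i = 1$ at a relative interior point of $P_B(M)$, so $i$ is in every basis. For $\bm{a}'$ as in the statement we have $\bm{a}' > \bm{0}$ and $\bm{a}'(U) \leq r_U$ for all $U$. The rescaled vector $\widehat{\bm{a}}'$ therefore dominates $\bm{a}'$, and it lies in $P_B(M)$ by Lemma~\ref{lem:faces} because it is close to $\widehat{\bm{a}}$. Thus $\bm{a}' \in P(M)$, and $\widehat{\bm{a}}'$ attains the maximum by \eqref{eq:jensen}.
\end{proof}

We now show that any matroid can be made adapted by discarding independent sets, at no cost in vacancy entropy. The construction is a form of the principal partition; compare \cite{Fuj80}.

\begin{lemma}\label{lem:adapt}
    If $\bm{0} < \bm{a} \in P(M)$, then there is a matroid $M'$ adapted to $\bm{a}$ such that $\I(M') \subseteq \I(M)$ and $\Xi_{M'}(\bm{a}) = \Xi_M(\bm{a})$.
\end{lemma}
\begin{proof}
    Let $\bm{b} \in P_B(M)$ attain $\Xi_M(\bm{a})$, and let $P_B(M')$ be the face of $P_B(M)$ with $\bm{b}$ in its relative interior. Then $\I(M') \subseteq \I(M)$, $\bm{a} \in P(M')$, and $\Xi_{M'}(\bm{a}) = \Xi_M(\bm{a})$. Form $\widehat{\bm{a}}$ with respect to $M'$. For small $t > 0$, the vector $(1-t)\bm{b} + t\widehat{\bm{a}}$ lies in $P_B(M')$ and dominates $\bm{a}$. If $\bm{b} \neq \widehat{\bm{a}}$, then by concavity and \eqref{eq:jensen} it has a strictly larger objective value than $\bm{b}$. This is impossible, so $\widehat{\bm{a}} = \bm{b}$ and $M'$ is adapted to $\bm{a}$.
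\end{proof}

\section{Lower Bound: Two Matroids}\label{sec:two}

\subsection{Proof of Theorem~\ref{thm:main-bethe}}

Fix $\epsilon > 0$. For matroids $M_1,M_2$ on $E$ and $\bm{a} \in P(M_1) \cap P(M_2)$, define
\[
    \Phi(M_1,M_2,\bm{a}) = h_g(\bm{a}) + \sum_i a_i \log a_i + (1+\epsilon)\sum_i \eta(a_i) - \Xi_{M_1}(\bm{a}) - \Xi_{M_2}(\bm{a}),
\]
where $g$ is as in the theorem. We will prove that $\Phi \geq 0$, and the capacity bound then follows by letting $\epsilon \to 0$. For \eqref{eq:bases}, take $\bm{b} = \bm{c} = \bm{a}$ and let $t \to \infty$ in $g(t\bm{w})/(t\bm{w})^{\bm{a}} \geq \cpc_{\bm{a}}(g)$.

\paragraph{Step 1: Choose a minimizer.} Suppose $\Phi$ takes a negative value, and let $E$ be as small as possible for this to happen. Then $E \neq \emptyset$, since otherwise $\Phi = 0$. By Theorem~\ref{thm:edmonds} we have $\Newt(g) = P(M_1) \cap P(M_2)$, so $\Phi$ is finite and lower semicontinuous in $\bm{a}$. There are finitely many matroids on $E$. We may therefore choose $(M_1,M_2,\bm{a})$ minimizing $\Phi$ over all pairs of matroids on $E$ and all $\bm{a}$.

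If $a_i = 0$, then deleting $i$ preserves $h_g(\bm{a})$ and does not increase $\Phi$, contrary to the choice of $E$. So $\bm{a} > \bm{0}$. Now replace each matroid by the one given by Lemma~\ref{lem:adapt}. This only removes terms from $g$, so we still have a minimizer. Thus we may assume that $M_1$ and $M_2$ are both adapted to $\bm{a}$.

If $a_i = 1$, then $i$ is a coloop of both matroids and $1+x_i$ is a factor of $g$. Since $\cpc_1(1+x) = 1$, deleting $i$ again does not increase $\Phi$. Therefore $0 < a_i < 1$ for all $i$.

\paragraph{Step 2: Take second derivatives.} Let $T = T_{M_1} \cap T_{M_2}$. From now on $U$ ranges over the components of both matroids, and a component of both is counted twice. Let $S$ and $\Sigma$ be given by Lemma~\ref{lem:hessian} for $g$ at $\bm{a}$.

By Lemma~\ref{lem:local}, we can move from $\bm{a}$ in both directions along any $\bm{v} \in T$ while staying in $\Newt(g)$. Hence $T$ is contained in the range of $\Sigma$, and the second derivative of $\Phi$ along $\bm{v}$ is non-negative. That is,
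\begin{equation}\label{eq:second-order}
    \bm{v}^\top \Sigma^+ \bm{v} \leq \sum_i \left(\frac{1}{a_i} - \frac{1+\epsilon}{1-a_i}\right) v_i^2 + \sum_{U \text{ slack}} \frac{\bm{v}(U)^2}{r_U - \bm{a}(U)} \qquad \text{for all } \bm{v} \in T.
\end{equation}

\paragraph{Step 3: Average over a random direction.} The set $S$ is independent in both matroids, so $X_U = |S \cap U|$ takes values in $[0,r_U]$. Its mean is $\bm{a}(U)$. Since $\E[X_U(r_U - X_U)] \geq 0$, we have
\begin{equation}\label{eq:variance}
    \Var(X_U) \leq \bm{a}(U)\big(r_U - \bm{a}(U)\big).
\end{equation}
In particular $X_U = \bm{a}(U)$ almost surely for tight $U$, which means that $\bm{v} = \bm{1}_S - \bm{a}$ lies in $T$.

Substitute this $\bm{v}$ into \eqref{eq:second-order} and take expectations. The left side becomes $\tr(\Sigma^+\Sigma) \geq \dim T$. Using $\E[v_i^2] = a_i(1-a_i)$ and \eqref{eq:variance} on the right side, we obtain
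\[
    \dim T \leq |E| - (2+\epsilon)\,\bm{a}(E) + \sum_{U \text{ slack}} \bm{a}(U).
\]
On the other hand, each tight component imposes one equation on $T$ and has $\bm{a}(U) = r_U \geq 1$. Thus
\[
    \dim T \geq |E| - \sum_{U \text{ tight}} \bm{a}(U).
\]
The sum of $\bm{a}(U)$ over all components of both matroids is $2\bm{a}(E)$. The two bounds therefore give $\epsilon\,\bm{a}(E) \leq 0$, which is a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:main-count}}

We first need an estimate on the binomial probabilities
\[
    u(n,k) = \binom{n}{k}\left(\frac{k}{n}\right)^k\left(1-\frac{k}{n}\right)^{n-k}.
\]

\begin{lemma}\label{lem:binomial}
    For $1 \leq k \leq n$ and $m = \min(k,n-k)$, we have
    \[
        u(n,k) \geq \frac{1}{e\sqrt{k}} \qquad \text{and} \qquad u(n,k)^2 \leq \frac{m^m}{(m+1)^{m+1}}.
    \]
\end{lemma}
\begin{proof}
    Let $e_j = (1+1/j)^j$ with $e_0 = 1$, which is an increasing sequence. Then $u(n+1,k)/u(n,k) = e_{n-k}/e_n \leq 1$. So $u(n,k)$ decreases in $n$ to $k^ke^{-k}/k! \geq 1/(e\sqrt{k})$.

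    The second claim is trivial for $m = 0$. For $m \geq 1$ we have
    \[
        u(n,k) = u(n,m) \leq u(2m,m) = \binom{2m}{m}4^{-m} \leq \frac{1}{\sqrt{3m+1}},
    \]
    where the last step follows by induction from $(2m+1)^2(3m+4) \leq (2m+2)^2(3m+1)$. It remains to show $(m+1)e_m \leq 3m+1$. For $m \geq 7$ this follows from $e_m < e$. For $m = 1,\ldots,6$ the left side is at most $4,\ 6.75,\ 9.5,\ 12.3,\ 15,\ 17.7$, respectively.
\end{proof}

We now prove the theorem, which is trivial for $k = 0$. Averaging the $d$ bases shows that $\frac{1}{d}\bm{1}$ lies in both base polytopes. Let $\theta = k/n$, and apply Theorem~\ref{thm:main-bethe} with $\bm{b} = \bm{c} = \frac{1}{d}\bm{1}$ and $\bm{a} = \frac{\theta}{d}\bm{1}$. Writing $N_j$ for the number of common independent $j$-sets, we get
\begin{equation}\label{eq:univariate}
    \inf_{t > 0} \sum_{j=0}^n N_j t^{j-k} \geq \cpc_{\bm{a}}(g) \geq \frac{(d/\theta)^k\,(1-\theta/d)^{dn-k}}{(1-\theta)^{2(n-k)}} = \frac{L(n,d,k)}{u(n,k)^2}.
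\end{equation}

A common basis exists by Theorem~\ref{thm:edmonds}, so $N_0,\ldots,N_n$ are positive. By Theorem~\ref{thm:lc} there is then some $\gamma > 0$ with $N_j \leq N_k\gamma^{j-k}$ for all $j$. We compare with a geometric series, as in \cite{BLP23}. Setting $s = \gamma t$ and using the symmetry $s \mapsto 1/s$, the left side of \eqref{eq:univariate} is at most
\[
    N_k \inf_{s > 0} \sum_{j=0}^n s^{j-k} \leq N_k \inf_{0<s<1} \frac{s^{-m}}{1-s} = N_k\, \frac{(m+1)^{m+1}}{m^m} \leq \frac{N_k}{u(n,k)^2},
\]
where $m = \min(k,n-k)$. Therefore $N_k \geq L(n,d,k)$. \qed

\section{Lower Bound: Real Stable Polynomials}\label{sec:stable}

In this section we prove Theorem~\ref{thm:main-stable}. We may assume $p \neq 0$. In terms of the vacancy entropy, the claim is that
\begin{equation}\label{eq:stable-goal}
    \cpc_{\bm{a}}(p_M) \geq (\bm{1}-\bm{a})^{\bm{1}-\bm{a}}\, e^{\Xi_M(\bm{a})} \cpc_{\bm{a}}(p) \qquad \text{for all } \bm{a} \in P(M).
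\end{equation}
We use induction on $|E|$. The case $E = \emptyset$ is trivial, so let $E \neq \emptyset$ and assume \eqref{eq:stable-goal} for all smaller ground sets. If some $a_i = 0$, then setting $x_i = 0$ changes neither capacity, and \eqref{eq:stable-goal} follows by deleting $i$.

\paragraph{Step 1: Remove a component of rank at most two.} We prove \eqref{eq:stable-goal} when $M$ is adapted to $\bm{a}$ and has a component $U$ of rank $r \leq 2$. There are no loops since $\bm{a} > \bm{0}$, so $r \in \{1,2\}$. Let $\bm\alpha$ and $\bm\beta$ be the restrictions of $\bm{a}$ and $\widehat{\bm{a}}$ to $U$. Then $\bm\alpha = \theta\bm\beta$ for $\theta = \bm{a}(U)/r$.

There are unit vectors $\bm{u}_i \in \R^r$ for $i \in U$, equal on parallel elements, such that $\sum_i \beta_i \bm{u}_i\bm{u}_i^\top = I$. This is clear for $r = 1$. For $r = 2$, the masses $\bm\beta(K)$ of the parallel classes $K$ are at most $1$ and sum to $2$. They are therefore the side lengths of a closed, possibly degenerate, planar polygon. If the side for $K$ has direction angle $2\varphi_K$, we take $\bm{u}_i = (\cos\varphi_K,\sin\varphi_K)^\top$ for $i \in K$.

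Now consider the real stable polynomial
\[
    q(\bm{x}) = \det\Big(I + \sum_{i \in U} x_i \bm{u}_i\bm{u}_i^\top\Big).
\]
Its coefficient $q_S$ is the Gram determinant of $(\bm{u}_i)_{i \in S}$. So $0 \leq q_S \leq 1$, and $q_S = 0$ unless $S \in \I(M)$. If $\theta < 1$, then at $\bm{x} = \bm\alpha/(1-\theta)$ we have $q(\bm{x}) = (1-\theta)^{-r}$ and $x_i\partial_{x_i}\log q(\bm{x}) = \alpha_i$. Hence
\begin{equation}\label{eq:q-cap}
    \bm\alpha^{\bm\alpha}\cpc_{\bm\alpha}(q) = (1-\theta)^{-r(1-\theta)} = e^{r\eta(\theta)}.
\end{equation}
By the continuity in Lemma~\ref{lem:hessian}, this also holds for $\theta = 1$.

Write $p = p(\bm{x},\bm{y})$, where $\bm{y}$ is indexed by $E \setminus U$, and let $\bm{a}'$ be the restriction of $\bm{a}$ to $E \setminus U$. The polynomial $f(\bm{y}) = q(\partial_{\bm{x}})p(\bm{x},\bm{y})|_{\bm{x}=\bm{0}}$ is real stable. Applying Theorem~\ref{thm:AO} to $p(\cdot,\bm{y})$ and $q$ for each fixed $\bm{y} > \bm{0}$, and using \eqref{eq:q-cap}, gives
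\[
    \cpc_{\bm{a}'}(f) \geq (\bm{1}-\bm\alpha)^{\bm{1}-\bm\alpha}\, e^{r\eta(\theta)} \cpc_{\bm{a}}(p).
\]
Let $M' = M \setminus U$. Since $U$ is a direct summand, the bounds on $q_S$ and the inductive hypothesis give
\[
    p_M(\bm{1}) \geq f_{M'}(\bm{1}) \geq (\bm{1}-\bm{a}')^{\bm{1}-\bm{a}'}\, e^{\Xi_{M'}(\bm{a}')} \cpc_{\bm{a}'}(f).
\]
We also have $\Xi_M(\bm{a}) = r\eta(\theta) + \Xi_{M'}(\bm{a}')$ by Lemma~\ref{lem:local}. So $p_M(\bm{1})$ is at least the right side of \eqref{eq:stable-goal}. Applying this to $p(\bm{z} \odot \cdot)$ for every $\bm{z} > \bm{0}$ proves \eqref{eq:stable-goal} in this case.

\paragraph{Step 2: Reduce to positive coefficients.} For $0 < \delta < 1$, define
\[
    p^\delta(\bm{x}) = \sum_S p_S \prod_{i \in S}(x_i + \delta)\prod_{i \notin S}(1+\delta x_i).
\]
This is real stable, because $x \mapsto \frac{x+\delta}{1+\delta x}$ preserves the upper half-plane. All $2^{|E|}$ of its coefficients are positive. They dominate those of $p$, and they converge to those of $p$ as $\delta \to 0$. If \eqref{eq:stable-goal} holds for $p^\delta$, then for each $\bm{z} > \bm{0}$ the ratio $(p^\delta)_M(\bm{z})/\bm{z}^{\bm{a}}$ is at least the right side of \eqref{eq:stable-goal} for $p$. Letting $\delta \to 0$ proves \eqref{eq:stable-goal} for $p$.

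So we may assume that all coefficients of $p$ are positive. Then $\Newt(p) = [0,1]^E$, and $\Newt(p_M) = P(M)$ for every $M$.

\paragraph{Step 3: Take second derivatives at a minimizer.} Fix $\epsilon > 0$ and define
\[
    \Phi(M,\bm{a}) = h_{p_M}(\bm{a}) - h_p(\bm{a}) + (1+\epsilon)\sum_i \eta(a_i) - \Xi_M(\bm{a}).
\]
As before, it suffices to prove $\Phi \geq 0$. Choose $(M,\bm{a})$ minimizing $\Phi$ over all matroids on $E$ and all $\bm{a} \in P(M)$, and suppose the minimum is negative. Then \eqref{eq:stable-goal} fails at $(M,\bm{a})$, so $\bm{a} > \bm{0}$. By Lemma~\ref{lem:adapt} we may assume $M$ is adapted to $\bm{a}$. By Step 1, every component has rank $r_U \geq 3$. In particular there are no coloops, so $0 < a_i < 1$ for all $i$.

Let $\Sigma$ and $C$ be the covariance matrices given by Lemma~\ref{lem:hessian} at $\bm{a}$, for $p_M$ and $p$ respectively. Both have diagonal entries $a_i(1-a_i)$. The matrix $C$ is invertible, and Lemma~\ref{lem:cov} applies to it. Put $y_U = r_U - \bm{a}(U)$. For $\bm{v} \in T_M$, the second derivative of $\Phi$ along $\bm{v}$ is non-negative, and so
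\[
    Q(\bm{v}) := \bm{v}^\top C^{-1}\bm{v} + \sum_{U \text{ slack}} \frac{\bm{v}(U)^2}{y_U} \geq \bm{v}^\top\Sigma^+\bm{v} + (1+\epsilon)\sum_j \frac{v_j^2}{1-a_j}.
\]
Since $\bm{v}$ is in the range of $\Sigma$, Cauchy--Schwarz gives $\bm{v}^\top\Sigma^+\bm{v} \geq v_i^2/\Sigma_{ii}$ for each $i$. Therefore
\begin{equation}\label{eq:Q}
    Q(\bm{v}) \geq \lambda_i v_i^2 \quad \text{for all } \bm{v} \in T_M \text{ and } i \in E, \qquad \text{where } \lambda_i = \frac{1}{a_i} + \frac{2+\epsilon}{1-a_i}.
\end{equation}

\paragraph{Step 4: Choose test directions.} Let $A$ be the matrix whose rows are the vectors $\bm{1}_U$, one for each component. Define
\[
    Y = \diag(y_U), \qquad G = ACA^\top \succ 0, \qquad R = CA^\top(G+Y)^{-1}AC \succeq 0.
\]
Fix $i \in E$, and let $\bm{z} = (G+Y)^{-1}AC\bm{e}_i$ and $\bm{v} = C(\bm{e}_i - A^\top\bm{z}) = (C-R)\bm{e}_i$. Then $A\bm{v} = Y\bm{z}$. This shows that $\bm{v} \in T_M$, and also that
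\[
    Q(\bm{v}) = \big(v_i - \bm{z}^\top Y\bm{z}\big) + \bm{z}^\top Y\bm{z} = v_i.
\]
By \eqref{eq:Q} we get $\lambda_i v_i \leq 1$. Since $v_i = a_i(1-a_i) - R_{ii}$, this says
\begin{equation}\label{eq:R}
    \lambda_i R_{ii} \geq \lambda_i a_i(1-a_i) - 1 = (1+\epsilon)a_i.
\end{equation}

\paragraph{Step 5: Compare traces.} Inverting the two bounds of Lemma~\ref{lem:cov} gives $\diag(\lambda_i) \preceq (3+\epsilon)C^{-1}$. Summing \eqref{eq:R} over $i$, we obtain
\[
    (1+\epsilon)\,\bm{a}(E) \leq (3+\epsilon)\tr(C^{-1}R) = (3+\epsilon)\tr\big((G+Y)^{-1}G\big).
\]
Lemma~\ref{lem:cov} also gives $G \preceq \diag(\bm{a}(U))$, and so $G + Y \preceq \diag(r_U)$. Since every $r_U \geq 3$,
\[
    \tr\big((G+Y)^{-1}G\big) = \tr\big(I - (G+Y)^{-1}Y\big) \leq \sum_U \Big(1 - \frac{y_U}{r_U}\Big) = \sum_U \frac{\bm{a}(U)}{r_U} \leq \frac{\bm{a}(E)}{3}.
\]
Combining these gives $1 + \epsilon \leq 1 + \frac{\epsilon}{3}$, which is a contradiction. \qed

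\section{Failure of Stronger Bounds}\label{sec:failure}

\subsection{Random partition matroids}

We prove Proposition~\ref{prop:sharp}. Let $M_1$ be the partition matroid with $n$ parts of size $d$, and let $M_2$ be its image under a uniformly random permutation of the ground set. Each has $\binom{n}{k}d^k$ independent $k$-sets. The expected number of common ones is therefore
\[
    \frac{\binom{n}{k}^2 d^{2k}}{\binom{dn}{k}} = \frac{L(n,d,k)}{u(dn,k)} \leq e\sqrt{k} \cdot L(n,d,k),
\]
by Lemma~\ref{lem:binomial}. Some permutation gives at most this many. \qed

\subsection{A positively correlated pair}

We prove Proposition~\ref{prop:fail} using the example of Seymour and Welsh \cite{SW75}. Consider the binary matroid on the following eight vectors of $\mathbb{F}_2^4$: the vector $\bm{t} = (1,1,1,1)$, the vector $\bm{e}_4$, and the three pairs $\{\bm{e}_j, \bm{e}_j + \bm{t}\}$ for $j \leq 3$. Its bases are as follows:
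\begin{itemize}
    \item $12$ contain both $\bm{t}$ and $\bm{e}_4$, with one vector from each of two pairs,
    \item $8$ contain only $\bm{t}$, with one vector from each pair,
    \item $16$ contain only $\bm{e}_4$, of which $12$ contain a whole pair and $4$ do not, and
    \item $12$ contain neither, with one whole pair and one vector from each other pair.
\end{itemize}
Let $p$ be its basis generating polynomial, with the variable $x_1$ of $\bm{t}$ scaled by $\sqrt{2}$ and the variable $x_2$ of $\bm{e}_4$ scaled by $1/\sqrt{2}$. This polynomial is strongly log-concave \cite{AOV21}. The four classes of bases now have weights $12,\ 8\sqrt{2},\ 8\sqrt{2},\ 12$. So $\bm{a} = \nabla\log p(\bm{1})$ has $a_1 = a_2 = \frac{1}{2}$, and $\cpc_{\bm{a}}(p) = p(\bm{1}) = 24 + 16\sqrt{2}$.

Let $M$ be the matroid whose only circuit is $\{1,2\}$, and let $\bm{b} = (\frac{1}{2},\frac{1}{2},1,\ldots,1)$. The right side of Theorem~\ref{thm:main-stable} is then $\frac{1}{2}p(\bm{1}) = 12 + 8\sqrt{2}$. Sending $x_1 = x_2 \to \infty$ with the other variables equal to $1$ shows that
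\[
    \cpc_{\bm{a}}(p_M) \leq 16\sqrt{2} < 12 + 8\sqrt{2}.
\]
For $q = (x_1+x_2)\prod_{i \geq 3}(1+x_i)$, the left and right sides of Theorem~\ref{thm:AO} are these same two numbers. \qed

\section{An Aside on the Quantum Permanent}\label{sec:aside}

We close by explaining how \eqref{eq:bases} relates to the bound in \cite[Sec.~7]{GL26}. Let $\bm{u}_i,\bm{v}_i \in \C^n$ be unit vectors with $\sum_i a_i\bm{u}_i\bm{u}_i^* = \sum_i a_i\bm{v}_i\bm{v}_i^* = I$, where $\bm{a} > \bm{0}$. These define a separable doubly stochastic operator. By the Cauchy--Binet formula, its quantum permanent is
\[
    \mathrm{QP} = \sum_{|B| = n} \bm{a}^B \,\big|\det(\bm{u}_i)_{i \in B}\big|^2\, \big|\det(\bm{v}_i)_{i \in B}\big|^2.
\]
It is shown in \cite{GL26}, using Theorem~\ref{thm:AO}, that $\mathrm{QP} \geq (\bm{1}-\bm{a})^{\bm{1}-\bm{a}}$.

Let $M_1$ and $M_2$ be the matroids of the two families of vectors. The product of determinants vanishes unless $B$ is a common basis, and it is at most $1$ by Hadamard's inequality. Hence
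\[
    \sum_{B \in \B(M_1) \cap \B(M_2)} \bm{a}^B \geq (\bm{1}-\bm{a})^{\bm{1}-\bm{a}},
\]
which is \eqref{eq:bases} with $\bm{w} = \bm{a}$. This inequality no longer mentions the vectors, and Theorem~\ref{thm:main-bethe} shows that it holds for all matroids, including those for which no such vectors exist.

\end{document}
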